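\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\disc}{\operatorname{disc}}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On sets with few pinned cross-ratios and superquadratic growth in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the finite sets $A\subset\C$ that determine nearly the least possible number of cross-ratios pinned at infinity, or equivalently of similarity classes of triangles. If this number is at most $K|A|^2$ then, up to factors $K^{O(1)}|A|^{o(1)}$, a large subset of $A$ has a small sum set or, after a shift, a small product set.

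As a consequence we obtain superquadratic expanders in three variables, the least number of variables for which they can exist. For instance, $(x-y)z/(xz+z+1)$ takes at least $|A|^{2+c}$ values on $A\times A\times A$ for every large finite $A\subset\C$, where $c>0$ is absolute.
\end{abstract}
\maketitle

\section{Introduction and results}

If the last argument of the cross-ratio $[a,b,c,d]=\frac{(a-b)(c-d)}{(a-c)(b-d)}$ is sent to infinity, what remains is
\[
r(a,b,c)=\frac{a-b}{a-c}.
\]
We call this the \emph{shape} of the triple $(a,b,c)$. For finite sets $A_1,A_2,A_3\subset\C$, let $R[A_1,A_2,A_3]$ be the set of shapes of the triples in $A_1\times A_2\times A_3$ with distinct entries, and let $R[A]=R[A,A,A]$. We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ when $X\le CY$ for an absolute constant $C$. Logarithms are natural.

\medskip
Two triples have the same shape exactly when a map $x\mapsto ax+b$ takes one to the other. So, for $A$ viewed as a planar point set, $|R[A]|$ is within a constant factor of the number of similarity classes of triangles, possibly degenerate, with vertices in $A$. The Szemer\'edi--Trotter theorem gives $|R[A]|\gg|A|^2/\log|A|$; see Solymosi and Tardos \cite{ST}. Arithmetic and geometric progressions have $|R[A]|\ll|A|^2$. This raises an inverse problem.

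\begin{question}\label{q1}
Do all sets for which $|R[A]|$ is close to $|A|^2$ come from arithmetic or geometric progressions?
\end{question}

Structure theorems in this spirit are known for sets with few congruence classes of triangles, by Mansfield and Passant \cite{MP}, and for sets with few angles, by Bhowmick, Roche-Newton and Warren \cite{BRW}. For similarity classes the usual counting argument stops short. Few shapes force about $|A|^4$ collinear triples in $A\times A$, but the Szemer\'edi--Trotter theorem allows that many triples on lines of any given richness, even on lines with three points.

The second question concerns \emph{superquadratic expanders}. These are rational functions that take at least $|A|^{2+c}$ values as their variables range over an arbitrary large finite set $A$. Balog, Roche-Newton and Zhelezov \cite{BRZ} showed that $(A-A)(A-A)(A-A)$, which has six variables, grows in this way. Rudnev \cite{Ru} did so for the cross-ratio, which has four. See \cite{RW,HRS} for later examples. To our knowledge, every known example has at least four variables, and two variables obviously cannot suffice.

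\begin{question}\label{q2}
Is there a superquadratic expander in three variables?
\end{question}

The number field constructions of \cite{BSSZ} show that some care is needed here. The natural candidate $xy+z$ does not even grow quadratically over the reals \cite{RSW}.

\medskip
We answer both questions affirmatively. By a \emph{one-parameter group} we mean a conjugate, in $PGL_2(\C)$, of the group of translations or of the group of dilations. Such a group $G$ has one or two fixed points, is determined by them, and acts simply transitively on their complement. A finite set $B$ in this complement can thus be identified with a subset of $G$. Its doubling constant there is called the \emph{$G$-doubling} of $B$. We call $G$ \emph{affine} if it fixes $\infty$. In that case the $G$-doubling is $|B+B|/|B|$ for translations, and $|(B-z)(B-z)|/|B|$ for dilations about $z$.

Our main result is the following.

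\begin{theorem}\label{inv}
There is an absolute constant $C$ such that the following holds for every $\epsilon>0$, $n\ge n_0(\epsilon)$ and $K\ge1$. Let $A_1,A_2,A_3\subset\C$ have $n$ elements each, and suppose that $|R[A_1,A_2,A_3]|\le Kn^2$. Then there are an affine one-parameter group $G$ and subsets $B_i\subseteq A_i$ with $|B_i|\ge n/(Kn^\epsilon)^C$, each of $G$-doubling at most $(Kn^\epsilon)^C$.
\end{theorem}

Conversely, if $B$ has $G$-doubling $K$ for an affine $G$, then $|R[B]|\le K^4|B|^2$ by the Pl\"unnecke--Ruzsa inequality. So Theorem \ref{inv} has the right form, apart from the factor $n^\epsilon$ and the value of $C$.

\begin{theorem}\label{exp}
There is an absolute constant $c>0$ with the following property. Let $u_1,u_2,u_3$ be M\"obius transformations, and suppose that no affine one-parameter group $G$ satisfies
\begin{equation}\label{deg}
u_1^{-1}Gu_1=u_2^{-1}Gu_2=u_3^{-1}Gu_3.
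\end{equation}
Then the function $r(u_1(x),u_2(y),u_3(z))$ takes at least $|A|^{2+c}$ values on $A\times A\times A$, for every sufficiently large finite $A\subset\C$. In particular, for such $A$,
\[
\left|\left\{\frac{(x-y)z}{xz+z+1}:\ x,y,z\in A,\ xz+z+1\ne0\right\}\right|\ge|A|^{2+c}.
\]
\end{theorem}

The cross-ratio also grows superquadratically when one of its four variables is confined to three prescribed values, which need not belong to $A$.

\begin{corollary}\label{pins}
There is an absolute constant $\delta>0$ such that, for any distinct $z_1,z_2,z_3\in\C P^1$ and any sufficiently large finite $A\subset\C$, one of the three sets $\{[a,b,c,z_i]:a,b,c\in A\}$ has at least $|A|^{2+\delta}$ elements.
\end{corollary}

Two pins would not be enough, as a geometric progression and the pins $0,\infty$ show. In the last section we prove that the hypothesis of Theorem \ref{exp} is necessary, and say what the method does not give.

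\section{Proofs of main results}

The proofs use the product formula of a number field. The idea of combining it with positivity, so as to compare two points of one fibre with two independent points, is taken from OpenAI's proof of the weak pinned distance conjecture \cite{OAI}. Lemma \ref{local} is a version of that idea for a single absolute value. Lemma \ref{cells}, which makes it applicable to shapes, is the main new step. Its accounting of questions about valuations is reminiscent of the query complexity argument of P\'alv\"olgyi and Zhelezov \cite{PZ}. The final passage from rich lines to progressions follows Elekes \cite{El}.

\subsubsection*{Preliminaries}
We need two incidence theorems. The first is due to Solymosi and Tardos \cite{ST}, and the second to Petridis, Roche-Newton, Rudnev and Warren \cite{PRRW}.

\begin{theorem}\label{SoTa}
Let $A\subset\C$ have $n$ elements, and let $k\ge3$. The number of maps that take at least $k$ points of $A$ into $A$ is $O(n^4/k^3)$ for invertible affine maps, and $O(n^6/k^5)$ for M\"obius transformations.
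\end{theorem}

\begin{theorem}\label{aff}
Let $L$ be a finite set of invertible maps $x\mapsto ax+b$ of $\C$, regarded as points $(a,b)$ of the plane. Suppose that every line contains at most $M$ of them, and every vertical line at most $m$. Then the number of solutions of $g^{-1}h=g'^{-1}h'$ in $L$ is $O(m^{1/2}|L|^{5/2}+M|L|^2)$.
\end{theorem}

We also use the Balog--Szemer\'edi--Gowers theorem \cite{TV}. If an $n$-element subset of an abelian group has energy at least $n^3/Q$, where $Q\ge2$, then it has a subset of size at least $n/Q^{O(1)}$ and doubling at most $Q^{O(1)}$.

For a place $v$ of a number field, let $|\cdot|_v$ be a corresponding absolute value. If $v$ is archimedean, we take the usual modulus in a complex embedding. The product formula states that there are weights $w_v>0$ with
\begin{equation}\label{pf}
\sum_v w_v\log|z|_v=0\qquad\text{for all }z\ne0.
\end{equation}

A \emph{triangle} is an element $\omega=(x_1,x_2,x_3)$ of $A_1\times A_2\times A_3$, where $|A_i|=n$. Its \emph{edge of type $j$} is the pair $\omega_j$ obtained by deleting $x_j$. Let $\mu$ be the counting measure, divided by $n^3$ for triangles and by $n^2$ for edges. Given sets of edges of the three types, of measures $p_1,p_2,p_3$, the Loomis--Whitney inequality says that
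\begin{equation}\label{lw}
\mu\{\omega:\text{ all three edges of $\omega$ lie in these sets}\}\le(p_1p_2p_3)^{1/2}.
\end{equation}

The following weak form of Szemer\'edi's regularity lemma comes from the usual energy increment; cf.\ \cite{FK}. Let $\rho$ be a $[0,1]$-valued function on the edges of one type, and let $\eta>0$. Then these edges can be partitioned into at most $M(\eta)$ rectangles (product sets) $S$, with constants $d_S$, so that
\begin{equation}\label{reg}
\sum_S\ \sup_{f,g}\left|\int_S(\rho(x,y)-d_S)f(x)g(y)\,d\mu\right|\le\eta .
\end{equation}
Here $f,g$ range over complex functions bounded by $1$. For random variables $X,Y$ we put $\disc(X,Y)=\sup_{f,g}|\E f(X)g(Y)-\E f(X)\,\E g(Y)|$, over the same $f,g$.

\medskip
Theorem \ref{inv} rests on the next statement, which says that many coincidences of shapes come from very rich maps. For an affine map $g$, let $k_i(g)=|\{x\in A_i:g(x)\in A_i\}|$.

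\begin{proposition}\label{rich}
Under the hypotheses of Theorem \ref{inv}, put $Q=C_\epsilon Kn^\epsilon$, where $C_\epsilon$ is large in terms of $\epsilon$. Then for some $j$ there are at least $n^4/Q$ pairs of triangles of equal shape for which the affine map $g$ taking the first to the second has $k_j(g)\ge n/Q$.
\end{proposition}

We may assume that all the $A_i$ lie in a number field. Indeed, take the $\mathbb Q$-algebra generated by $A=A_1\cup A_2\cup A_3$, and invert the non-zero elements of the forms $a-b$ and $(a-b)(a'-c')-(a'-b')(a-c)$, with all letters in $A$. By the Nullstellensatz the resulting algebra has a homomorphism to $\overline{\mathbb Q}$. This homomorphism is injective on $A$, and it preserves both collinearity and non-collinearity in $A\times A$.

For an edge $(x,y)$ with $x\ne y$, put $\ell_v(x,y)=\log|x-y|_v$. The shape $r$ of a triangle $\omega$ determines the differences $\ell_v(\omega_i)-\ell_v(\omega_j)$, since $1-r=(x_2-x_3)/(x_1-x_3)$.

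The plan is as follows. We first sort the edges into cells which can almost be read off from the shape, and within which no $\ell_v$ has large rare fluctuations. We then take two random triangles with the same shape and cells. Suppose that an edge of the first and one end of the corresponding edge of the second always leave many choices for the other end. We show that this makes a certain average of $\log|z|_v$ non-negative at every place and positive at some, contrary to \eqref{pf}. Hence an edge has only $O_\epsilon(n)$ likely images, and the affine maps have to be rich.

\begin{lemma}\label{cells}
For every $\epsilon>0$ there is $p_0>0$ such that the following holds for all $\eta>0$ and $n\ge n_0(\epsilon,\eta)$. There are a set of \emph{live} edges, partitioned into \emph{cells} each consisting of edges of one type, and a set $\F$ of triangles with distinct entries and live edges, with these properties.

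(i) One has $\mu(\F)\ge0.8$, and every live edge lies in at least $0.9n$ triangles of $\F$.

(ii) Put two triangles of $\F$ in the same \emph{class} if they have the same shape and their corresponding edges lie in the same cells. There are at most $n^\epsilon|R[A_1,A_2,A_3]|$ classes.

(iii) The edges of each type are partitioned into rectangles, and each cell lies in one rectangle. If $(X,Y)$ is the edge of a given type in a uniformly random triangle of $\F$, and $S$ is its rectangle, then $\E\disc(X,Y\mid S)\le\eta$.

(iv) For a live edge, let $u_v$ be its value of $\ell_v$ minus a median of $\ell_v$ on its cell. For each place $v$ there is $t_v\ge0$ such that, integrating over the live edges of all three types,
\[
\int|u_v|\,d\mu\ge p_0t_v,\qquad \int|u_v|^3\,d\mu\le12t_v^3 .
\]
\end{lemma}

\begin{proof}
We shall repeatedly split cells and delete edges and triangles. At each stage, the triangles not yet deleted are called live, all their edges are live, and the classes and the $u_v$ refer to the current cells. Let $h$ be the binary entropy function, $\psi(x)=x\log(e/x)$, and $\beta=10^{-8}\epsilon$.

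Consider splitting a cell $c$ into $c'$ and $c\setminus c'$, with $q=|c'|/|c|\in(0,1)$. The \emph{gain} of this splitting is $\mu(c)h(q)$. Its \emph{cost} is $\sum_Z\mu(Z)h(q_Z)$, where $Z$ runs over the classes whose triangles have an edge in $c$, and $q_Z$ is the proportion of triangles of $Z$ with that edge in $c'$. The splitting is \emph{cheap} if its cost is at most $\beta$ times its gain.

Costs will be estimated by guessing. Suppose that $q\le1/2$ and that, on some of the classes $Z$, we guess whether the edge lies in $c'$, making one guess per class. If the guess is wrong on a set of triangles of measure at most $\delta q\mu(c)$, where $\delta\le1$, then by concavity of $h$ these classes contribute at most
\begin{equation}\label{guess}
\mu(c)\psi(\delta q)\le3\psi(\delta)\,\mu(c)h(q)
\end{equation}
to the cost. Here we used $h\le\psi$ and the fact that the classes have total measure at most $\mu(c)$.

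\smallskip
\emph{Step 1: rare fluctuations give a cheap splitting.} Fix a place at which $u=u_v$ is not identically zero. Let $p(s)$ be the measure of the set of live edges, of all types, with $|u|\ge s$. Let $t>0$ maximise $t^4p(t)$, and put $p=p(t)$. Thus
\begin{equation}\label{tail}
p(\lambda t)\le\lambda^{-4}p\qquad(\lambda>0).
\end{equation}
We claim that there is a cheap splitting if $p<p_0$. We choose $\theta$ small in terms of $\beta$, then $\kappa$ small in terms of $\theta$, and then $p_0$ small in terms of $\kappa$.

Note that the differences $u(\omega_i)-u(\omega_j)$ are constant on each class. Call a cell, and its edges, \emph{risky} if at least a proportion $\kappa$ of its edges have $|u|\ge\theta t$. By \eqref{tail}, the risky edges have measure at most $p/(\kappa\theta^4)$.

Suppose first that the non-risky edges with $|u|\ge\theta t$ have measure at least $\theta p$. For a non-risky cell $c$, let $c'$ be the set of its edges with $|u|\ge\theta t$, so that $q<\kappa$. Call a class \emph{flagged} if two of the three values $u(\omega_j)$ differ by at least $\theta t/2$. A triangle in a flagged class has an edge with $|u|\ge\theta t/4$, so the flagged classes have measure $O_\theta(p)$. On the unflagged classes, guess that the edge is not in $c'$. When this guess is wrong, all three edges have $|u|\ge\theta t/2$. By \eqref{lw} and \eqref{tail}, such triangles have measure $O_\theta(p^{3/2})$.

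On the other hand, $\sum q\mu(c)\ge\theta p$, summing over the non-risky cells. By averaging, there is a non-risky cell with $q>0$ for which the flagged classes have measure $O_\theta(q\mu(c))$ and the wrong guesses have measure $O_\theta(\sqrt p\,q\mu(c))$. The flagged classes contribute $O_\theta(\mu(c)h(q)/\log(1/\kappa))$ to the cost. The others are covered by \eqref{guess}, with $\delta=O_\theta(\sqrt{p_0})$. So this splitting is cheap.

Suppose now that the non-risky edges with $|u|\ge\theta t$ have measure less than $\theta p$. Changing the sign of $u$ if necessary, we may assume that the risky edges with $u\ge t$ have measure at least $p/4$. By averaging, there is $s\in[t/2,t]$ such that the edges with $|u-s|\le\theta t$ have measure at most $4\theta\,p(t/4)=O(\theta p)$. For a risky cell $c$, let $c'$ be the set of its edges with $u\ge s$. Then $q\le1/2$, because $0$ is a median of $u$ on $c$.

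In a class with $\omega_j\in c$, choose a non-risky edge $\omega_i$ if there is one, and guess that $\omega_j\in c'$ exactly when $u(\omega_j)-u(\omega_i)\ge s$. If there is none, guess arbitrarily. The guess can be wrong only if all three edges are risky, or $|u(\omega_i)|\ge\theta t$, or $|u(\omega_j)-s|\le\theta t$. Summed over the risky cells, the wrong guesses have measure
\[
O\big((p/\kappa\theta^4)^{3/2}+\theta p\big)=O(\theta p).
\]
Since $\sum q\mu(c)\ge p/4$, some risky cell has $q>0$ and satisfies \eqref{guess} with $\delta=O(\theta)$. This splitting is cheap, and the claim is proved.

\smallskip
\emph{Step 2: the construction.} Start with one cell of each type, and give every triangle weight $W=1$. We use the following deletion rule, at the start and after every operation.
\begin{itemize}
\item A triangle \emph{fails} if it has two equal entries or $W<n^{-\epsilon}$.
\item An edge fails if it lies in at least $n/100$ failed triangles.
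\item A vertex, that is, an element of one of the $A_i$, fails if it lies in at least $n/100$ failed edges.
\end{itemize}
An edge is live if neither it nor its ends have failed. A triangle is live if it has not failed and its edges are live. Weights never increase, and only the weights of live triangles are changed.

Put $\eta'=\eta/15$ and $M=M(\eta')$. The construction proceeds in rounds, each with two parts.

(a) For each type, let $n\rho(x,y)$ be the number of live triangles containing the edge $(x,y)$. Apply \eqref{reg} with $\eta'$, intersect the cells with the resulting rectangles, and divide the weights of the live triangles by $M^3$.

(b) As long as a cheap splitting exists, perform one. Multiply the weights in each affected class $Z$ by $q_Z$ on the part with the edge in $c'$, and by $1-q_Z$ on the rest.

We stop after the first round in which the deleted triangles have measure at most $\eta'$. There are at most $1+1/\eta'$ rounds. Let $\F$ be the final set of live triangles.

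The weight is constant on each class. Both operations preserve the property that the weights of the classes of any one shape add up to at most $1$. Live classes have weight at least $n^{-\epsilon}$, which gives (ii).

The quantity $\sum_c\mu(c)\log|c|$ is non-negative and starts at no more than $6\log n$. It never increases, and a splitting decreases it by its gain. Hence all the cheap splittings together cost at most $6\beta\log n$. A splitting increases $\int\log(1/W)\,d\mu$ by its cost, and part (a) increases it by at most $3\log M$. So the failed triangles have measure at most
\[
\frac3n+\frac{6\beta\log n+O_\eta(1)}{\epsilon\log n}\le10^{-7}.
\]
It follows that the failed edges of each type have measure at most $10^{-5}$, and that each $A_i$ has at most $0.002n$ failed vertices. A live edge therefore lies in at least $(1-0.03-0.002)n$ live triangles, and (i) follows.

During the last round, $\rho$ changed by at most $\eta'$ in $L^1(\mu)$. So the summands $\epsilon_S$ in \eqref{reg}, computed with the final $\rho$, add up to at most $2\eta'$. Put $m_S=\int_S\rho\,d\mu$. Then $\E[f(X)g(Y)\mid S]$ is within $2\epsilon_S/m_S$ of the uniform average of $f(x)g(y)$ over $S$. Hence $\disc(X,Y\mid S)\le6\epsilon_S/m_S$. The rectangle $S$ has probability $m_S/\mu(\F)$, so (iii) follows.

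Finally, no cheap splitting remains. If $u_v\equiv0$, put $t_v=0$. Otherwise let $t_v$ be the maximiser from Step 1. Then $p(t_v)\ge p_0$, while $p(s)\le3\min(1,(t_v/s)^4)$ for all $s$. This gives (iv).
\end{proof}

The next lemma concerns one place $v$. Put $\|x\|=|x|_v^{1/s}$, where $s>0$, and $s\ge1$ if $v$ is archimedean. Then $\|\cdot\|$ satisfies the triangle inequality. Let $X\ne Y$ be random elements of the field, and let $S,T,U$ be random variables such that $U$ determines $T$ and $T$ determines $S$. All of these take finitely many values. Let $X'$ be a conditionally independent copy of $X$ given $(Y,U)$, and $Y'$ one of $Y$ given $(X,U)$. Put
\begin{gather*}
\xi=\log\|X-Y\|,\qquad \sigma^2=\E\Var(\xi\mid T),\qquad \gamma=\E\big|\E[\xi\mid U]-\E[\xi\mid T]\big|,\\
\Delta=\E\Big[1_{X\ne X'}\log\frac{\|X-Y\|}{\|X-X'\|}\Big]+\E\Big[1_{Y\ne Y'}\log\frac{\|X-Y\|}{\|Y-Y'\|}\Big].
\end{gather*}

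\begin{lemma}\label{local}
Suppose that $\sigma\le3$, $\E\disc(X,Y\mid S)\le\eta$ and $\Pp(X=X')+\Pp(Y=Y')\le\eta$, where $\eta>0$. Then, for an absolute constant $c_1>0$,
\[
\Delta\ge c_1\gamma^3-O(\eta^{1/4}).
\]
If $v$ is archimedean and $s=1$, then also $\Delta\ge10^{-4}-\sigma-O(\eta^{1/4})$.
\end{lemma}

\begin{proof}
For $t\in\R$, let $k_t(x,y)=\exp(-e^{-t}\|x-y\|)$, and abbreviate $k_t(X,Y)$ to $k_t$. Then $k_t$ is the distribution function of $\xi+N$ given $\xi$, where $N$ is independent of everything else and $\Pp(N\le z)=\exp(-e^{-z})$. In particular,
\begin{equation}\label{kint}
\int_\R\big(k_t(x,x')-k_t(x,y)\big)\,dt=\log\frac{\|x-y\|}{\|x-x'\|},\qquad
k_t^2=k_{t-\log2},\qquad\int_\R k_t(1-k_t)\,dt=\log2 ,
\end{equation}
and the first integrand has constant sign.

Moreover, $k_t(x,y)=\E_\chi\,\chi(x)\overline{\chi(y)}$ for a random function $\chi$ of modulus $1$. In the archimedean case this holds because $k_t(x,0)$ is the characteristic function of a stable law in the plane. In the non-archimedean case, choose an exponentially distributed radius of mean $e^t$, and give independent random signs to the balls of that radius.

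We first work conditionally on a value of $S$. Let $\sigma_0$ be the conditional value of $\sigma$. Let $\eta_0$ be the conditional value of $\eta+\disc(X,Y)+\Pp(X=X')+\Pp(Y=Y')$. Put
\[
F(t)=\E k_t,\qquad\Gamma(t)=\Var\E[k_t\mid U],\qquad\Gamma^*(t)=\E\big(\E[k_t\mid U]-\E[k_t\mid T]\big)^2 .
\]
We shall prove that
\begin{equation}\label{cond}
\Delta\ge\tfrac14\int_\R\Gamma^*\,dt-O\big((1+\sigma_0)\eta_0^{1/4}\big),
\end{equation}
and that, if $v$ is archimedean and $s=1$,
\begin{equation}\label{conda}
\Delta\ge10^{-4}-\sigma_0-O\big((1+\sigma_0)\eta_0^{1/4}\big).
\end{equation}

Let $\xi''$ be a conditionally independent copy of $\xi$ given $T$, and let $k_t''$ be the corresponding copy of $k_t$. Then $\Gamma^*\le\Gamma$, $\Gamma^*\le\E\Var(k_t\mid T)$, and
\begin{equation}\label{within}
\int_\R\E\Var(k_t\mid T)\,dt=\tfrac12\int_\R\E(k_t-k_t'')^2\,dt\le\tfrac12\E|\xi-\xi''|\le\sigma_0 .
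\end{equation}
On the event $X\ne X'$, put $\zeta=(\log\|X-X'\|-\xi)_+$, and put $\zeta=0$ otherwise. By the triangle inequality, $\zeta\le\log2+|\log\|X'-Y\|-\xi|$. So $(\E\zeta^2)^{1/2}\le1+2\sigma_0$, and similarly for $Y'$. These bounds make \eqref{cond} and \eqref{conda} trivial if $\eta_0>2^{-16}$. Assume therefore that $\eta_0\le2^{-16}$.

\smallskip
\emph{Positivity.} Fix $t$. For each $\chi$, let $a=\E[\chi(X)\mid Y,U]$ and $b=\E[\chi(Y)\mid X,U]$, and let $a_0,b_0$ be their means. Averaging also over $\chi$, put
\[
V=\E|a-a_0|^2+\E|b-b_0|^2,\qquad P(t)=\E|a_0|^2+\E|b_0|^2 .
\]
Then
\[
\delta(t):=\E k_t(X,X')+\E k_t(Y,Y')-2F(t)=V+P(t)-2F(t).
\]
The discrepancy bound gives $P(t)\ge2F(t)-2\eta_0$. Also
\[
\E\big[\chi(X)\overline{\chi(Y)}\mid U\big]-a_0\overline{b_0}
=\E\big[(a-a_0)\overline{\chi(Y)}\mid U\big]+a_0\,\E\big[\,\overline{b-b_0}\mid U\big].
\]
Averaging this over $\chi$ and taking second moments gives $\Gamma(t)\le2V$. Hence
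\begin{equation}\label{pos}
\delta(t)+2\eta_0\ge\tfrac12\Gamma(t).
\end{equation}

\smallskip
\emph{Integration over $t$.} By \eqref{kint}, $\Delta=\int\delta^*(t)\,dt$, where
\[
\delta^*(t)=\E\big[1_{X\ne X'}(k_t(X,X')-k_t)\big]+\E\big[1_{Y\ne Y'}(k_t(Y,Y')-k_t)\big]\ge\delta(t)-\eta_0 .
\]
The function $F$ is continuous and increases from $0$ to $1$. Let $J=[t_-,t_+]$ be the interval on which $\sqrt{\eta_0}\le F\le1-\sqrt{\eta_0}$. Since $k_t$ increases with $t$, on the event $X\ne X'$ we have
\[
\int_{\R\setminus J}\big(k_t(X,X')-k_t\big)\,dt\ge-\zeta\,\big(k_{t_-}+1-k_{t_+}(X,X')\big).
\]
The triangle inequality gives $1-k_t(X,X')\le(1-k_t(X,Y))+(1-k_t(X',Y))$. So the bracket on the right has second moment $O(\sqrt{\eta_0})$. The same applies to $Y'$, and by the Cauchy--Schwarz inequality
\[
\int_{\R\setminus J}\delta^*\,dt\ge-O\big((1+\sigma_0)\eta_0^{1/4}\big).
\]

Put $D=\int_J(\delta+2\eta_0)\,dt$, so that $\int_J\Gamma\,dt\le2D$ by \eqref{pos}. We have $\Var k_t\le\Gamma(t)+\E\Var(k_t\mid T)$, and hence
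\begin{equation}\label{varJ}
\int_J\Var k_t\,dt\le2D+\sigma_0 .
\end{equation}
Since $F(1-F)=\Var k_t+\E k_t(1-k_t)$, it follows from \eqref{kint} that $\tfrac12\sqrt{\eta_0}\,|J|\le2D+\sigma_0+1$. As $\int_J\delta^*\,dt\ge D-3\eta_0|J|$, we conclude that
\begin{equation}\label{DD}
\Delta\ge\tfrac12D-O\big((1+\sigma_0)\eta_0^{1/4}\big).
\end{equation}
Outside $J$ one has $|k_t-k_t''|\le k_{t_-}+k''_{t_-}+(1-k_{t_+})+(1-k''_{t_+})$. Arguing as in \eqref{within} and using Cauchy--Schwarz, we get $\int_{\R\setminus J}\Gamma^*\,dt=O(\sigma_0\eta_0^{1/4})$. Together with \eqref{DD}, this proves \eqref{cond}.

\smallskip
\emph{The archimedean case with $s=1$.} The Fourier transform of $e^{-\tau|z|}$ on $\R^2$ is proportional to $\tau(\tau^2+|y|^2)^{-3/2}$. Doubling $\tau$ divides this by at most $4$, so $P(t-\log2)\ge P(t)/4$. Also $F(t-\log2)=F(t)^2+\Var k_t$, by \eqref{kint}. Therefore
\[
\delta(t-\log2)+2\eta_0+2\Var k_t\ge\tfrac12F(t)-2F(t)^2 .
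\]
Since $F'\le1$, there is an interval $I$ of length $1/16$ on which $1/16\le F\le1/8$. On $I$ the right-hand side is at least $3/128$. Both $I$ and $I-\log2$ lie in $J$, because $F(t-\log2)\ge F(t)^2$. Integrating over $I$ and using \eqref{pos} and \eqref{varJ}, we obtain $5D+2\sigma_0\ge3/2048$. Now \eqref{conda} follows from \eqref{DD}.

\smallskip
\emph{Averaging over $S$.} We have $\E\eta_0\le3\eta$ and $\E\sigma_0^2=\sigma^2\le9$. So the error terms average to $O(\eta^{1/4})$, and \eqref{conda} gives the second assertion of the lemma.

For the first assertion, let $\Gamma^*$ now be unconditional, and put $\bar\xi=\E[\xi\mid T]$. We have
\[
\E[\xi\mid U]-\bar\xi=\int_\R\big(\E[k_t\mid T]-\E[k_t\mid U]\big)\,dt .
\]
For $L>0$, the range $|t-\bar\xi|>L$ contributes to $\gamma$ at most
\[
2\,\E\int_{|t-\bar\xi|>L}|k_t-1_{t>\bar\xi}|\,dt=2\,\E\big(|\xi+N-\bar\xi|-L\big)_+=O(1/L).
\]
By Cauchy--Schwarz, the remaining range contributes at most $(2L\int\Gamma^*dt)^{1/2}$. If $\gamma>0$, take $L$ to be a large constant multiple of $1/\gamma$. This gives $\int\Gamma^*dt\gg\gamma^3$, and \eqref{cond} completes the proof.
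\end{proof}

\begin{proof}[Proof of Proposition \ref{rich}]
Apply Lemma \ref{cells}, with $\eta$ small in terms of $p_0$. Let $\omega$ be uniform in $\F$, and let $\omega'$ be uniform in the class of $\omega$. For each type $j$ we use the setting of Lemma \ref{local} with
\[
(X,Y)=\omega_j',\qquad U=\omega_j .
\]
Here $T$ is the common cell of these two edges, and $S$ is the rectangle containing it. We claim that
\begin{equation}\label{coll}
\Pp(X=X')+\Pp(Y=Y')>\eta\qquad\text{for some }j.
\end{equation}

Suppose not. Let $\Delta_{v,j}$ be the quantity $\Delta$ formed with $|\cdot|_v$ in place of $\|\cdot\|$. By \eqref{pf},
\begin{equation}\label{zero}
\sum_v w_v\sum_j\Delta_{v,j}=0 ,
\end{equation}
and only finitely many terms are non-zero. If $v$ is non-archimedean and $t_v=0$, then $\ell_v$ is constant on cells. In this case $|X-Y|_v=|X'-Y|_v=|X-Y'|_v$, so $\Delta_{v,j}\ge0$ by the ultrametric inequality. We show that $\sum_j\Delta_{v,j}>0$ at every other place. Since there is an archimedean place, this contradicts \eqref{zero}.

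Fix such a place $v$ and write $t=t_v$. For a live edge of type $j$, let $f_j$ be its value of $\ell_v$ minus the conditional mean of $\ell_v(\omega_j)$ on its cell. By (i) and (iv) of Lemma \ref{cells}, $f_j(\omega_j)$ has $L^2$ norm at most $3t$ and $L^3$ norm at most $5t$.

First we show that the three values $f_j(\omega_j)$ often differ. Let $m$ be a median of $f_1$ on the live edges of type $1$. Let $y>m$, and let $p_j$ be the measure of the live edges of type $j$ with $f_j>y$. Then $p_1\le1/2$. Put $p=\max_jp_j$. By (i), the triangles of $\F$ with at least one such edge have measure at least $0.9p$. By \eqref{lw}, those with three such edges have measure at most $p/\sqrt2$. So $\min_jf_j(\omega_j)\le y<\max_jf_j(\omega_j)$ with probability at least $0.06\sum_jp_j$.

Integrate over $y>m$, and argue symmetrically for $y<m$. Since a median minimises the mean absolute deviation on each cell, we get
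\[
\E\Big(\max_jf_j(\omega_j)-\min_jf_j(\omega_j)\Big)\ge0.06\sum_j\int|f_j-m|\,d\mu\ge0.06\int|u_v|\,d\mu\ge0.06\,p_0t .
\]

Let $\bar f_j$ be the mean of $f_j(\omega_j)$ on the class of $\omega$. The differences $f_i(\omega_i)-f_j(\omega_j)$ are constant on classes, so they equal $\bar f_i-\bar f_j$. Hence $\E|\bar f_j|\ge0.02\,p_0t$ for some $j$. For this $j$, put $\phi=\E[f_j(\omega_j')\mid\omega_j]$. By H\"older's inequality,
\[
(0.02\,p_0t)^2\le\E\bar f_j^{\,2}=\E\big[\phi\,f_j(\omega_j)\big]\le\|\phi\|_1^{1/2}\,\|\phi\|_3^{1/2}\cdot5t\le\|\phi\|_1^{1/2}(5t)^{3/2}.
\]
Thus $\|\phi\|_1\gg p_0^4t$.

Now apply Lemma \ref{local} to all three types, with $s=t$ if $v$ is non-archimedean and $s=\max(1,t)$ if $v$ is archimedean. In each case $\Delta=\Delta_{v,j}/s$ and $\sigma\le3t/s\le3$. If $t\ge10^{-5}s$, then the type chosen above has $\gamma=\|\phi\|_1/s\gg p_0^4$. In this case
\[
s^{-1}\sum_j\Delta_{v,j}\ge c_2\,p_0^{12}-O(\eta^{1/4})>0
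\]
for an absolute constant $c_2>0$. Otherwise $v$ is archimedean, $s=1$ and $\sigma\le3\cdot10^{-5}$. Then each $\Delta_{v,j}$ is positive, by the second assertion of the lemma. This proves \eqref{coll}.

Take $j$ as in \eqref{coll}, and suppose that $\Pp(X=X')>\eta/2$. The other case is symmetric. For an edge $U$, let $\mathcal N(U)$ be the set of edges $(x,y)$ with $\Pp(X=x\mid Y=y,\,U)\ge\eta/4$. Then $|\mathcal N(U)|\le4n/\eta$, and $\omega_j'\in\mathcal N(\omega_j)$ with probability at least $\eta/4$.

By (i) and (ii), the classes with fewer than $\eta n^{1-\epsilon}/(16K)$ triangles have total probability at most $\eta/12$. Each pair $(\omega,\omega')$ in a class $Z$ has probability $1/(|\F||Z|)$. So there are $\gg\eta^2n^{4-\epsilon}/K$ pairs of triangles of equal shape with $\omega_j'\in\mathcal N(\omega_j)$.

For these pairs, $(\omega_j,\omega_j')$ takes at most $4n^3/\eta$ values. Each value determines the affine map $g$, and extends to at most $k_j(g)$ pairs of triangles. Hence at least half of the pairs have $k_j(g)\gg\eta^3n^{1-\epsilon}/K$. Since $\eta$ depends only on $\epsilon$, the proposition follows.
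\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Let $Q$ be as in Proposition \ref{rich}. We may assume that $Q$ is less than a small fixed power of $n$, since otherwise singletons will do.

The proposition gives $\sum_gk_1(g)k_2(g)k_3(g)\ge n^4/Q$, summed over the affine maps with $k_j(g)\ge n/Q$. By Theorem \ref{SoTa}, there are $O(Q^3n)$ such maps. So half of the sum comes from maps with $k_1k_2k_3\gg n^3/Q^4$. We obtain a set $L$ of $\gg n/Q$ maps, each with $k_i(g)\gg n/Q^4$ for $i=1,2,3$.

By Cauchy--Schwarz,
\[
\sum_{g,h\in L}|\{x\in A_1:\ g(x),h(x)\in A_1\}|\ge|L|^2n/Q^{O(1)} .
\]
So $k_1(hg^{-1})\ge n/Q^{O(1)}$ for at least $|L|^2/Q^{O(1)}$ pairs $(g,h)$. By Theorem \ref{SoTa}, these maps $hg^{-1}$ take at most $Q^{O(1)}n$ values. Hence the equation $hg^{-1}=h'g'^{-1}$, which is equivalent to $h'^{-1}h=g'^{-1}g$, has at least $|L|^3/Q^{O(1)}$ solutions in $L$.

By Theorem \ref{aff}, at least $n/Q^{O(1)}$ maps of $L$ lie on one line of the $(a,b)$-plane. Such maps either have a common slope or take a common value at some point. In both cases they lie in a coset $g_0G$ of an affine one-parameter group $G$.

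Thus, for each $i$, at least $n/Q^{O(1)}$ elements of $G$ each take at least $n/Q^{O(1)}$ points of $A_i$ into $g_0^{-1}(A_i)$. Discard the fixed point of $G$, if necessary, and identify the remaining points with elements of $G$. The common energy of $A_i$ and $g_0^{-1}(A_i)$ in $G$ is then at least $n^3/Q^{O(1)}$. By Cauchy--Schwarz, so is the energy of $A_i$. The Balog--Szemer\'edi--Gowers theorem provides the sets $B_i$. Finally, $Q^{O(1)}\le(Kn^\epsilon)^C$ for large $n$.
\end{proof}

For the remaining results we need the following standard form of the sum-product phenomenon.

\begin{lemma}\label{two}
If a set $B$ has doubling at most $Q$ with respect to two different one-parameter groups $G,G'$, then $|B|\ll Q^6$.
\end{lemma}

\begin{proof}
Assume that $|B|\ge3$. There are sets $\Lambda\subset G$ and $\Lambda'\subset G'$, each of size $|B|$, with $|\Lambda(B)|,|\Lambda'(B)|\le Q|B|$. The groups meet trivially, since each is determined by the fixed points of any of its non-trivial elements. So the $|B|^2$ maps $\lambda'\lambda^{-1}$, with $\lambda\in\Lambda$ and $\lambda'\in\Lambda'$, are distinct. Each takes at least $|B|$ points of $\Lambda(B)\cup\Lambda'(B)$ into the same set. After a change of coordinate moving this set off $\infty$, Theorem \ref{SoTa} gives $|B|^2\ll Q^6|B|$.
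\end{proof}

\begin{proof}[Proof of Theorem \ref{exp}]
Discard the at most three points of $A$ that some $u_i$ sends to $\infty$, and let $n=|A|$. Suppose that $|R[u_1(A),u_2(A),u_3(A)]|\le n^{2+2c}$, with $c$ small. By Theorem \ref{inv} with $\epsilon=c$, there are a set $B\subseteq A$ of size at least $n^{1-O(c)}$ and a one-parameter group $H$ such that $B$ has $H$-doubling at most $n^{O(c)}$.

Now $|R[u_1(B),u_2(B),u_3(B)]|\le|B|^{2+O(c)}$, so Theorem \ref{inv} applies again. It gives an affine one-parameter group $G$ and sets $B_i\subseteq B$ of size at least $n^{1-O(c)}$, such that $B_i$ has $u_i^{-1}Gu_i$-doubling at most $n^{O(c)}$. Being a large subset of $B$, each $B_i$ also has $H$-doubling at most $n^{O(c)}$. If $c$ is small enough, Lemma \ref{two} forces $u_i^{-1}Gu_i=H$ for $i=1,2,3$. This is \eqref{deg}, a contradiction.

For the example, let $u_1$ and $u_2$ be the identity, and let $u_3(z)=-1-1/z$. If \eqref{deg} held, then $u_3$ would permute the fixed points of $G$. There are at most two of these, and $\infty$ is one of them. This is impossible, because $u_3$ maps $\infty\mapsto-1\mapsto0\mapsto\infty$.
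\end{proof}

\begin{proof}[Proof of Corollary \ref{pins}]
Remove the $z_i$ from $A$, and let $n=|A|$. Let $\tau_i$ be a M\"obius transformation with $\tau_i(z_i)=\infty$. The cross-ratios of distinct $a,b,c\in A$ with $z_i$ form the set $R[\tau_i(A)]$.

Suppose that all three sets have size at most $n^{2+2\delta}$. Apply Theorem \ref{inv} three times, each time to the subset obtained before. We arrive at a set $B\subseteq A$ of size at least $n^{1-O(\delta)}$, which has doubling at most $n^{O(\delta)}$ for three one-parameter groups fixing $z_1$, $z_2$ and $z_3$ respectively. For small $\delta$ these groups coincide, by Lemma \ref{two}. But a one-parameter group has at most two fixed points.
\end{proof}

\section{More on Question \ref{q2}}

Theorem \ref{exp} describes all the superquadratic expanders of the form $r(u_1(x),u_2(y),u_3(z))$ with M\"obius transformations $u_i$, because its hypothesis is also necessary.

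\begin{proposition}
Suppose that \eqref{deg} holds for some affine one-parameter group $G$. Then for every $\epsilon>0$ there are arbitrarily large sets $A\subset\C$ with $|R[u_1(A),u_2(A),u_3(A)]|\le|A|^{2+\epsilon}$.
\end{proposition}

\begin{proof}
Replacing $A$ by $u_1(A)$, we may assume that $u_1$ is the identity. Then $u_2$ and $u_3$ normalise $G$.

Suppose that $G$ consists of dilations. After a shift, their centre is $0$, and $u_i(x)=\lambda_ix^{\pm1}$. Take $A=\{2^m:|m|\le N\}$, so that $u_i(A)=\lambda_iA$. The shape $(1-x_2/x_1)/(1-x_3/x_1)$ then takes $O(N^2)$ values.

If $G$ consists of translations, then $u_i(x)=\lambda_ix+\nu_i$. Let $P_m$ be the set of integer combinations of the numbers $\lambda_2^k\lambda_3^l$, $0\le k,l<m$, with coefficients in $[0,N)$. Let $d_m\le m^2$ be the dimension of the $\mathbb Q$-span of these numbers. Then $|P_m|\ge N^{d_m}$, and $|P_{m+1}-P_{m+1}|$ is at most $N^{d_{m+1}}$ times a constant independent of $N$. For $A=P_m$, each of the differences $x_1-x_2$ and $x_1-x_3$ lies in a fixed translate of $P_{m+1}-P_{m+1}$. Since $d_m$ grows at most polynomially, we can choose $m$ with $d_{m+1}\le(1+\epsilon/4)d_m$. Now let $N\to\infty$.
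\end{proof}

\begin{remark}
The constants $C$ and $c$ are effective, but we have not computed them, and the value of $c$ obtained in this way is small. We do not know whether the factor $n^\epsilon$ can be removed from Theorem \ref{inv}, nor whether a polynomial in three variables can be a superquadratic expander.

The argument also does not give the corresponding inverse theorem for unpinned cross-ratios. An affine map is determined by the image of one edge, and one edge is all that \eqref{coll} controls. A M\"obius transformation would require control of two adjacent edges at once.
\end{remark}

\end{document}
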